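\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\FF}{\mathcal F}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\gap}{gap}

\begin{document}

\title{Continuity of the Lyapunov exponent\\ for the skew-shift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Lyapunov exponent of a Schr\"odinger cocycle with
trigonometric polynomial potential over the skew-shift, on a torus of any
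dimension, is jointly continuous in frequency, coupling and energy at every
irrational frequency. No arithmetic condition and no lower bound on the
coupling are needed. For the cosine potential above Herman's threshold,
continuity holds at rational frequencies as well. Both results come from a
{\it propagation principle} for cocycles over a twisted torus extension of an
arbitrary dynamical system: as long as the top exponent stays separated from
the second one, continuity at one complex phase forces continuity at the others.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The top Lyapunov exponent of a linear cocycle is an infimum of continuous
functions of the data, so it is always upper semicontinuous. Lower
semicontinuity asks that no small perturbation can make two long expanding
products cancel each other, at any time scale, and this often fails. By the
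theorem of Ma\~n\'e and Bochi \cite{Bo}, a continuous $\SL(2,\R)$ cocycle over
a minimal, uniquely ergodic homeomorphism of a torus is either uniformly
hyperbolic or a uniform limit of cocycles with zero exponent.

For analytic cocycles over translations the situation is reversed. Bourgain
and Jitomirskaya \cite{BJ} proved that the exponent of a one-frequency
analytic Schr\"odinger operator is jointly continuous in energy and frequency
at every irrational frequency. Their theorem has been extended to several
frequencies \cite{B1,P} and to matrices of any size \cite{AJS}, and it is one
of the foundations of Avila's global theory \cite{Av}. These proofs use that
a translation is an isometry which preserves a complex neighborhood of the
torus. The logarithms of the norms of all iterates are then subharmonic on one
fixed domain, and almost invariant under a dense group of translations.

The skew-shift is the simplest minimal torus map without this property. It
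generates the potentials $\cos 2\pi P(n)$, with $P$ a polynomial, which are
standard models of pseudo-randomness \cite{B2}. Its $n$-th iterate shears the
torus at rate at least $n$, and the domain of subharmonicity shrinks
accordingly. For this reason its theory has rested on inductive schemes, which
need a Diophantine frequency and a strong estimate at an initial scale. In
this paper we prove the analogue of the Bourgain--Jitomirskaya Theorem for
trigonometric polynomials over the skew-shift, with neither assumption. The
shear will be our main tool.

\subsection{Bourgain--Jitomirskaya Theorem for the skew-shift}

Let $\T=\R/\Z$ and $d\geq 2$. The skew-shift with frequency $\alpha\in\T$ is
the map
\[
T_\alpha(x_1,\dots,x_d)=(x_1+\alpha,\;x_2+x_1,\;\dots,\;x_d+x_{d-1})
\]
of $\T^d$. It preserves Haar measure, and it is ergodic if $\alpha$ is
irrational. Given $v:\T^d\to\R$, a coupling $\lambda$ and an energy $E$, let
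\begin{equation}\label{schr}
A(x)=\begin{pmatrix}E-\lambda v(x)&-1\\1&0\end{pmatrix}.
\end{equation}
The Lyapunov exponent of the Schr\"odinger operator with potential
$\lambda v(T_\alpha^n x)$ is
\[
L(\alpha,\lambda,E)=\lim_{n\to\infty}\frac1n\int_{\T^d}
\ln\|A(T_\alpha^{n-1}x)\cdots A(x)\|\,dx .
\]
Our main result is the following.

\begin{thm}\label{main}
Let $d\geq2$ and let $v$ be a real trigonometric polynomial on $\T^d$. Then
$L:\T\times\C\times\C\to[0,\infty)$ is continuous at every
$(\alpha,\lambda,E)$ with $\alpha$ irrational.
\end{thm}

In particular, positivity of the exponent at an irrational frequency persists
under small changes of all three parameters.

For $d=1$ the exponent can be discontinuous at rational frequencies (see
\cite{AJS}). For $d\geq2$ this does not happen once the coupling is large
enough.

\begin{thm}\label{rational}
Let $d\geq2$ and $v(x)=u(x_d)$, where $u:\T\to\R$ is real analytic and not
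constant. There is $\lambda_0=\lambda_0(u)$ such that $L$ is continuous on
all of $\T\times\{|\lambda|>\lambda_0\}\times\C$. If $u$ is a trigonometric
polynomial of degree $q$, one can take $\lambda_0=1/|\hat u(q)|$.
\end{thm}

For $u(y)=2\cos2\pi y$ this gives $\lambda_0=1$, the threshold of Herman's
lower bound \cite{H}.

Continuity in the energy was proved for $d=2$ by Bourgain, Goldstein and
Schlag \cite{BGS}, for analytic $v$, a fixed Diophantine frequency and large
coupling. Extensions in the same regime include Gevrey potentials \cite{Kl}
and, recently, skew-shifts with a vector of frequencies \cite{WPP}. At small
coupling, Kr\"uger \cite{Kr} obtained continuity and positivity for a special
potential, near an energy at which the exponent can be computed. Han, Lemm and
Schlag \cite{HLS} made the scheme of \cite{BGS} effective for the cosine with
$\lambda\leq1$ and the golden mean. They have to assume a large deviation
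estimate at an initial scale, and they point out that no a priori estimate of
this kind is known. To our knowledge, continuity at all energies was open for
the cosine at small coupling, even for $d=2$ and the golden mean, and so was
continuity at Liouville frequencies.\footnote{We obtain no modulus of
continuity, and we do not treat general analytic $v$ at small coupling. Nor do
we address the conjecture that the exponent of the cosine model is positive
for all $\lambda\neq0$. For monotone discontinuous potentials, positivity at
all couplings was recently proved in \cite{JSY}.}

\subsection{Twisting and complex phases}

The proofs use only the last two coordinates of the skew-shift. Let $S$ be a
homeomorphism of a compact metric space $\Omega$, and let
$\phi,\psi:\Omega\to\T$ be continuous. We call
\begin{equation}\label{twist}
T(w,x,y)=(Sw,\;x+\phi(w),\;y+x+\psi(w))
\end{equation}
a {\bf twisted extension} of $S$. If $\mu$ is an $S$-invariant probability
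measure, not necessarily ergodic, then $\P_\mu=\mu\times dx\times dy$ is
$T$-invariant. We write $\E_\mu$ for the corresponding expectation.

Let $m\geq2$, $h>0$, and let $J\subset\R$ be an open interval. Let $A(w,x,y)$
be a continuous function with values in $\GL(m,\C)$, defined for $w\in\Omega$,
$|\operatorname{Im}x|<h$ and $\operatorname{Im}y\in J$, which is holomorphic
and $1$-periodic in $x$ and $y$. For each {\it height} $s\in J$ we get a
cocycle $A^s(w,x,y)=A(w,x,y+is)$ over $T$, with iterates
$A^s_n=(A^s\circ T^{n-1})\cdots A^s$. Put
\[
L_n(\mu,s)=\frac1n\E_\mu\ln\|A_n^s\|,\qquad
L(\mu,s)=\lim_{n\to\infty}L_n(\mu,s)=\inf_n L_n(\mu,s).
\]
By subharmonicity, $s\mapsto\int_\T\ln\|A^s_n(w,x,y)\|\,dy$ is convex for every
$(w,x)$, and hence so is $L(\mu,\cdot)$. Denote by $\sigma_1\geq\sigma_2$ the
two largest singular values of a matrix. By Kingman's Theorem, the limits
$\Lambda^s_j=\lim\frac1n\ln\sigma_j(A_n^s)$ exist $\P_\mu$-almost everywhere.
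We let $\gap(\mu,s)$ be the essential infimum of $\Lambda_1^s-\Lambda_2^s$. If
$\P_\mu$ is ergodic and $A$ has values in $\SL(2,\C)$, then
$\gap(\mu,s)=2L(\mu,s)$.

\begin{thm}\label{propagation}
Let $\mu_p\to\mu$ be a weak-$*$ convergent sequence of $S$-invariant
probability measures. Let $I\subset J$ be a compact interval with
$\inf_{s\in I}\gap(\mu,s)>0$. If $L(\mu_p,s)\to L(\mu,s)$ for one $s\in I$,
then the same holds for all $s\in I$.
\end{thm}

Any compact set of parameters can be made part of $\Omega$, so the theorem
also covers perturbations of the cocycle and of the dynamics. No regularity
beyond continuity is required in $w$.

Establishing continuity first at complex phases is a technique of Avila,
Jitomirskaya and Sadel \cite{AJS}. Over a circle rotation, they show that a
gap between the exponents implies domination at almost every nearby height,
and they return to the real phase by convexity. Nothing like this is known for
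the skew-shift, and we have information only at a distant height. We carry it
back in finitely many steps of a fixed size.

The exponent can drop only if, along a substantial set of orbits, some long
product is exponentially smaller than the product of the norms of its blocks.
If such a loss is visible in the average over $y$, then it is also visible at
neighboring heights, because these averages are Lipschitz in $s$. The
difficulty comes from losses on sets of $y$ of tiny measure, since these might
add up over the infinitely many time scales. In Section~\ref{sec-twist} we
show that the shear quickly erases any dependence on $y$. In
Section~\ref{sec-scales} we deduce that the tiny sets, at all scales together,
account for only a small fraction of the total loss. This gives a criterion
for continuity in Section~\ref{sec-criterion}, and the three theorems follow
in Section~\ref{sec-continuity}.

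\section{A twisting argument}\label{sec-twist}

If $\xi$ and $y$ are independent and uniform on $\T$, then the phases
$y+j\xi$ are pairwise independent. So an average of many functions of these
phases is nearly constant. We need a version of this fact in which the
functions also depend on $\xi$.

Fix $0<r\leq1$. Let $\FF(r)$ be the set of continuous plurisubharmonic
functions $F(\xi,y)$ on $\{|\operatorname{Im}\xi|<r,\
|\operatorname{Im}y|<r\}$ which are $1$-periodic in $y$ and satisfy
$|F|\leq1$. Unless stated otherwise, $C$ and $c$ denote positive constants
depending only on $r$.

For an interval $Q\subset\R$, let $\av{F}_Q$ be the average of $F$ over
$Q\times\T$, and let
\[
\osc_QF=\big\langle\,|F-\av F_Q|\,\big\rangle_Q .
\]
This is a seminorm, and $\osc_QF\leq2\av{|F-b|}_Q$ for every constant $b$.

We start with three estimates from potential theory. The second is a local
form of the splitting lemma of \cite{BGS}. Proofs are given in
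Appendix~\ref{app}.

\begin{lemma}\label{potential}
Let $F\in\FF(r)$ and $a=\osc_{[-2,2]}F$.
\begin{enumerate}[\rm(i)]
\item For real $y$ and $-1\leq t\leq1$,
\[
\int_{-2}^2|F(\xi+t,y)-F(\xi,y)|^2d\xi\leq C|t|.
\]
\item For $\tau>0$, the set of points of $[-1,1]\times\T$ at which
$|F-\av F_{[-2,2]}|>\tau$ has measure at most $C\exp(-c\tau a^{-1/3})$. It is
empty if $a=0$.
\item If $K\geq2$ and $Q\subset[-1,1]$ has length at least $1/K$, then
$\osc_QF\leq Ca^{1/3}\ln K$.
\end{enumerate}
\end{lemma}

Here is the main lemma of this section.

\begin{lemma}\label{twisting}
Let $K\geq4$ and $F_0,\dots,F_{K-1}\in\FF(r)$. Put
\[
G(\xi,y)=\frac1K\sum_{j=0}^{K-1}F_j(\xi,y+j\xi),\qquad
\omega(\xi)=\osc_{[\xi-2/K,\,\xi+2/K]}G .
\]
Then
\begin{align}
\int_{-1/2}^{1/2}\omega(\xi)\,d\xi&\leq CK^{-1/4},\label{tw-mean}\\
\sup_{|\xi|\leq1/2}\omega(\xi)&\leq
\frac{C\ln K}{K}\sum_{j=0}^{K-1}\big(\osc_{[-2,2]}F_j\big)^{1/3}.\label{tw-sup}
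\end{align}
\end{lemma}

\begin{proof}
For $|\xi|\leq1/2$ the interval defining $\omega(\xi)$ lies in $[-1,1]$. The
substitution $y\mapsto y+j\xi$ does not change $\osc_Q$, so \eqref{tw-sup}
follows from Lemma~\ref{potential}(iii).

To prove \eqref{tw-mean}, write $G=G^0+G^\perp$ with
$G^0(\xi)=\int G(\xi,y)\,dy$, and split each $F_j$ in the same way. Since $G^0$
is the average of the $F_j^0$, Lemma~\ref{potential}(i) bounds its contribution
to \eqref{tw-mean} by
\[
\sup_{|t|\leq4/K}\int_{-1}^1|G^0(\xi+t)-G^0(\xi)|\,d\xi\leq CK^{-1/2}.
\]
The contribution of $G^\perp$ is at most its norm in $L^1([-1,1]\times\T)$.

Divide $[-1,1]$ into $N=\lceil K^{1/2}\rceil$ intervals of length $2/N\leq1$.
For each such interval $Q$, let $H_{j,Q}(y)$ be the average of
$F_j^\perp(\xi,y)$ over $\xi\in Q$. By Lemma~\ref{potential}(i), replacing
$F_j^\perp$ by $H_{j,Q}$ on every $Q\times\T$ makes an error of at most
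$CN^{-1/2}$ in $L^2([-1,1]\times\T)$. The functions $H_{j,Q}$ have mean zero
and are bounded by $2$. Hence the functions $H_{j,Q}(y+j\xi)$, $0\leq j<K$,
are pairwise orthogonal on $\T^2$, and
\[
\int_{Q\times\T}\Big|\frac1K\sum_jH_{j,Q}(y+j\xi)\Big|^2
\leq\int_{\T^2}\Big|\frac1K\sum_jH_{j,Q}(y+j\xi)\Big|^2\leq\frac4K .
\]
Summing over $Q$, we get
$\|G^\perp\|_{L^2([-1,1]\times\T)}\leq CN^{-1/2}+2(N/K)^{1/2}\leq CK^{-1/4}$.
\end{proof}

\section{Counting scales}\label{sec-scales}

We return to a cocycle $A$ over a twisted extension. Given $0<r\leq1$ and
$M\geq1$, we say that $A$ is {\bf $(r,M)$-bounded} at height $s$ if it is
defined and satisfies $\|A^{\pm1}\|\leq e^M$ whenever
$|\operatorname{Im}x|\leq r$ and $|\operatorname{Im}y-s|\leq2r$. In this
section we fix such a height and an invariant measure $\mu$, and we drop both
from the notation. No assumption is made on the Lyapunov exponents.

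Let $f_N=\frac1{MN}\ln\|A_N^s\|$. The iterates of $T$ have the form
\begin{equation}\label{iterates}
T^j(w,x,y)=(S^jw,\;x+\phi_j(w),\;y+jx+\psi_j(w)),
\end{equation}
with $\phi_j,\psi_j:\Omega\to\T$. Therefore
$(\xi,y)\mapsto f_N(w,x+\xi/N,y)$ belongs to $\FF(r)$ for every
$(w,x)\in\Omega\times\T$. Accordingly, for a function $g$ on
$\Omega\times\T^2$ we define two functions of $(w,x)$ by
\[
\av g_N=\av{g(w,\cdot,\cdot)}_Q,\qquad \osc_Ng=\osc_Qg(w,\cdot,\cdot),
\qquad Q=[x-2/N,\,x+2/N].
\]
Note that $\E\av g_N=\E g$.

Fix an initial scale $n\geq1$ and let $n_k=2^kn$. For $0\leq l\leq k$ put
\[
g_k=f_{n_k},\qquad a_k=\osc_{n_k}g_k,\qquad
g_{l,k}=\frac1{2^{k-l}}\sum_{j=0}^{2^{k-l}-1}g_l\circ T^{jn_l}.
\]
By submultiplicativity, $g_k\leq g_{l,k}$, and so
\begin{equation}\label{a-split}
a_k\leq\osc_{n_k}g_{l,k}+2\av{g_{l,k}-g_k}_{n_k}.
\end{equation}
The means $\E g_k$ decrease with $k$, by a total amount
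\[
\delta_n=(L_n-L)/M ,
\]
which we call the {\it loss} beyond scale $n$.

Let $K=2^{k-l}$ and fix $(w,x)$. By \eqref{iterates},
\[
g_{l,k}(w,x+\xi/n_l,y)=\frac1K\sum_{j=0}^{K-1}F_j(\xi,y+j\xi),
\]
where $F_j\in\FF(r)$ and $\osc_{[-2,2]}F_j=(a_l\circ T^{jn_l})(w,x)$. In the
notation of Lemma~\ref{twisting},
\begin{equation}\label{omega}
\omega(\xi)=(\osc_{n_k}g_{l,k})(w,x+\xi/n_l).
\end{equation}
Integrating \eqref{tw-mean} over $(w,x)$, we obtain
\begin{equation}\label{decay}
\E\osc_{n_k}g_{l,k}\leq C2^{-(k-l)/4},
\end{equation}
the case $K<4$ being trivial.

\begin{cor}\label{y-independent}
Almost everywhere, $\Lambda_1^s=\lim_{N\to\infty}\frac1N\int_\T\ln\|A_N^s\|\,dy$.
\end{cor}

\begin{proof}
By \eqref{a-split} and \eqref{decay},
$\E|g_k-\int g_k\,dy|\leq2\E a_k\leq C2^{-k/4}+4\delta_n$. Letting
$n=k\to\infty$ shows that $\Lambda_1^s=\int\Lambda_1^s\,dy$ almost everywhere.
The claim follows by bounded convergence.
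\end{proof}

Oscillation is erased by the shear, and it can reappear only through a new
loss. So the loss should control the {\it number} of scales at which there is
oscillation. This is the content of the next lemma.

\begin{lemma}\label{counting}
There is $t_1=t_1(r)>0$ such that for all $0<t\leq t_1$ and $k_0\geq0$,
\[
\sum_{k\geq k_0}\P(a_k>t)\leq2t^{-2}\big(\delta_n+2^{-k_0/4}\big).
\]
\end{lemma}

\begin{proof}
Let $\epsilon=\delta_n+2^{-k_0/4}$. Fix $k_1\geq k_0$ and let
$\mathcal N(t)=\sum_{k=k_0}^{k_1}\P(a_k>t)$. Given a small $t$, put
$\kappa=\lceil60\log_2(1/t)\rceil$ and $K=2^\kappa$, so that
$K^{-1/4}\leq t^{15}$.

If $k_0\leq k<k_0+\kappa$, then \eqref{a-split} and \eqref{decay} with $l=0$
give $\P(a_k>t)\leq C\epsilon/t$. If $k\geq k_0+\kappa$, we take $l=k-\kappa$
in \eqref{a-split} and get
\begin{equation}\label{two-terms}
\P(a_k>t)\leq\P(\osc_{n_k}g_{l,k}>t/2)+\frac4t(\E g_l-\E g_k).
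\end{equation}
The last terms have sum at most $4\kappa\delta_n/t$.

By \eqref{omega} and translation invariance in $x$, the first term on the
right of \eqref{two-terms} is the expected Lebesgue measure of
$\{\xi\in[-1/2,1/2]:\omega(\xi)>t/2\}$. By \eqref{tw-mean}, this set always
has measure at most $Ct^{14}$. By \eqref{tw-sup}, it is empty unless
\begin{equation}\label{nonempty}
\frac1K\sum_{j=0}^{K-1}a_l^{1/3}\circ T^{jn_l}>\frac t{C\kappa}\geq2t^{4/3},
\end{equation}
where the last inequality holds for small $t$. Since
$a_l^{1/3}\leq t^{4/3}+2\cdot\one_{\{a_l>t^4\}}$, Markov's inequality bounds
the probability of \eqref{nonempty} by $2t^{-4/3}\P(a_l>t^4)$. Thus
\[
\P(\osc_{n_k}g_{l,k}>t/2)\leq Ct^{14-4/3}\,\P(a_l>t^4).
\]
We sum over $k$, noting that $k_0\leq l\leq k_1$. If $t_1(r)\leq1/2$ is small
enough, we obtain
\[
\mathcal N(t)\leq t^{-2}\epsilon+t^{12}\mathcal N(t^4),\qquad0<t\leq t_1 .
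\]
The number $Z=\sup_{0<t\leq t_1}t^2\mathcal N(t)$ is finite, and the last
inequality gives $Z\leq\epsilon+t_1^6Z$. Hence $Z\leq2\epsilon$. Now let
$k_1\to\infty$.
\end{proof}

We can now compare the pointwise losses with their averages over $y$. Put
\[
\Delta_k=g_{0,k}-g_k\in[0,2],\qquad
D_n(w,x)=\sup_{k\geq0}\int_\T\Delta_k(w,x,y)\,dy .
\]
The point of the following maximal inequality is that the coefficient of
$\delta_n$ can be made as small as we wish.

\begin{thm}\label{maximal}
For all $\tau,\theta\in(0,1)$ there are $t_*>0$ and $C_*>0$, depending only on
$r$, $\tau$ and $\theta$, such that for all $n\geq1$ and $k_0\geq0$,
\[
\P\Big(\sup_{k\geq k_0}\Delta_k>\tau\Big)\leq
\theta\delta_n+C_*\Big(2^{-k_0/4}+\P(D_n>t_*)\Big).
\]
\end{thm}

\begin{proof}
Let $0<t\leq\min\{t_1,\tau/4\}$, to be chosen below, and let $t_*=t/12$.
Enlarge the probability space by an independent variable $\beta$, uniform on
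$[-1,1]$. In this proof, $a_k$ and all quantities $\av\cdot_{n_k}$ and
$\osc_{n_k}$ are evaluated at $(w,x^{(k)})$, where $x^{(k)}=x+\beta/n_k$. This
does not change their distributions. Moreover, given $(w,x^{(k)})$, the point
$(x,y)$ is uniformly distributed on $[x^{(k)}-1/n_k,\,x^{(k)}+1/n_k]\times\T$.
We discard three events.

The first is $\{D_n^*>t/6\}$, where $D_n^*$ is the centered Hardy--Littlewood
maximal function of $D_n$ in the variable $x$. Since
$D_n\leq t/12+2\cdot\one_{\{D_n>t_*\}}$, the weak type inequality bounds its
probability by $Ct^{-1}\P(D_n>t_*)$.

The second is the event that for some $k\geq k_0$,
\[
\osc_{n_k}g_{0,k}>t/2\qquad\text{or}\qquad|g_{0,k}-\av{g_{0,k}}_{n_k}|>t .
\]
We have $\E|g_{0,k}-\av{g_{0,k}}_{n_k}|\leq2\E\osc_{n_k}g_{0,k}$. So by
\eqref{decay} this event has probability at most $Ct^{-1}2^{-k_0/4}$.

The third is the event that for some $k\geq k_0$,
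\[
a_k\leq t\qquad\text{and}\qquad|g_k-\av{g_k}_{n_k}|>\tau/2 .
\]
We condition on $(w,x^{(k)})$ and use Lemma~\ref{potential}(ii), and then
Lemma~\ref{counting}. The probability of this event is at most
\begin{multline*}
\sum_{j\geq0}C\exp\big(-c\tau2^{j/3}t^{-1/3}\big)
\sum_{k\geq k_0}\P(2^{-j-1}t<a_k\leq2^{-j}t)\\
\leq\big(\delta_n+2^{-k_0/4}\big)
\sum_{j\geq0}C4^jt^{-2}\exp\big(-c\tau2^{j/3}t^{-1/3}\big).
\end{multline*}
The last series tends to $0$ with $t$. We fix $t$ so that it is at most
$\theta$.

Suppose that none of the three events occurs, and let $k\geq k_0$. The
interval of radius $2/n_k$ about $x^{(k)}$ lies in the interval of radius
$3/n_k$ about $x$, so $\av{\Delta_k}_{n_k}\leq\frac32D_n^*\leq t/4$. Then
\eqref{a-split} with $l=0$ gives $a_k\leq t$. Consequently
\[
\Delta_k\leq|g_{0,k}-\av{g_{0,k}}_{n_k}|+\av{\Delta_k}_{n_k}
+|g_k-\av{g_k}_{n_k}|\leq t+\frac t4+\frac\tau2\leq\tau.\qedhere
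\]
\end{proof}

\section{A criterion for continuity}\label{sec-criterion}

Before stating the criterion we need a lemma on products of matrices. It is a
one-sided variant of the Avalanche Principle of Goldstein and Schlag
\cite{GS}, proved by the usual argument for the convergence of singular
directions in the Oseledets Theorem.

\begin{lemma}\label{matrices}
Let $B_0,B_1,\ldots\in\GL(m,\C)$ and $b\geq5$. For $N\geq1$ put
$W_N=B_N\cdots B_1$, and let
\[
\Gamma_N=\sum_{j=1}^N\ln\|B_j\|-\ln\|W_N\|,\qquad
\Gamma_0=\ln\frac{\|B_1\|\|B_0\|}{\|B_1B_0\|}.
\]
Assume that $\Gamma_0\leq b/5$ and that for all $N\geq1$,
\begin{equation}\label{hyp}
\sum_{j=1}^N\ln\frac{\sigma_1(B_j)}{\sigma_2(B_j)}\geq bN,\qquad
\Gamma_N\leq\frac{bN}{10}.
\end{equation}
Then $\|W_NB_0\|\geq\frac12e^{-\Gamma_0}\|W_N\|\|B_0\|$ for all $N\geq1$.
\end{lemma}

\begin{proof}
Choose unit vectors $e_N,e_N'$ with $W_N^*e_N'=\|W_N\|e_N$. The product
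$\sigma_1\sigma_2$ is submultiplicative, so
$\sigma_2(W_N)\leq e^{-bN+\Gamma_N}\prod_{j=1}^N\|B_j\|$. Since
$e_{N+1}=W_N^*B_{N+1}^*e'_{N+1}/\|W_{N+1}\|$, the component of $e_{N+1}$
orthogonal to $e_N$ has norm at most
\[
\frac{\sigma_2(W_N)\|B_{N+1}\|}{\|W_{N+1}\|}
\leq e^{-bN+\Gamma_N+\Gamma_{N+1}}\leq e^{-7bN/10}.
\]
After multiplying the vectors by unimodular constants, we have
$\|e_{N+1}-e_N\|\leq\sqrt2\,e^{-7bN/10}$, and hence
$\|e_N-e_1\|\leq2e^{-7b/10}$ for all $N$.

The singular value decomposition of $B_1$ gives
$\|B_1B_0\|\leq\|B_1\|(\|B_0^*e_1\|+e^{-b}\|B_0\|)$. Therefore
\[
\frac{\|B_0^*e_N\|}{\|B_0\|}\geq e^{-\Gamma_0}-3e^{-7b/10}
\geq e^{-\Gamma_0}(1-3e^{-b/2})\geq\frac12e^{-\Gamma_0}.
\]
Finally, $\|W_NB_0\|\geq\|B_0^*W_N^*e_N'\|=\|W_N\|\|B_0^*e_N\|$.
\end{proof}

The criterion says that it is enough to exclude averaged losses of one
definite size.

\begin{thm}\label{criterion}
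For all $r,\gamma\in(0,1]$ there is $t_*=t_*(r,\gamma)>0$ with the following
property. Let $A$ be $(r,M)$-bounded at height $s$, let $\mu_p\to\mu$, and
assume that $\gap(\mu,s)\geq\gamma M$. If
\begin{equation}\label{crit}
\lim_{n\to\infty}\limsup_{p\to\infty}\P_{\mu_p}(D_n>t_*)=0,
\end{equation}
then $L(\mu_p,s)\to L(\mu,s)$.
\end{thm}

\begin{proof}
Take $t_*$ from Theorem~\ref{maximal}, with $\tau=\gamma/40$ and $\theta=1/8$.
We first estimate $\delta_n$ for an arbitrary invariant measure. Let $n$ be so
large that $b=\gamma Mn/2\geq5$. Put $B_j=A_n^s\circ T^{jn}$ and
\[
\eta_n=\max\Big\{0,\;\gamma-\frac1{Mn}\ln\frac{\sigma_1(A_n^s)}{\sigma_2(A_n^s)}\Big\}.
\]
Let $\mathcal B$ be the event that the hypotheses of Lemma~\ref{matrices} fail.

The first inequality in \eqref{hyp} can fail only if
$\frac1N\sum_{j=1}^N\eta_n\circ T^{jn}>\gamma/2$ for some $N$. By the maximal
ergodic inequality, this has probability at most $2\E\eta_n/\gamma$. The second
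inequality holds if $\sup_k\Delta_k\circ T^n\leq\tau$. Indeed, $\Gamma_N$ is
nondecreasing for $N\geq1$, so for $N\leq2^k<2N$ we then have
\[
\Gamma_N\leq\Gamma_{2^k}=2^kMn\,\Delta_k\circ T^n\leq2NMn\tau=bN/10 .
\]
Lastly, $\Gamma_0=2Mn\Delta_1\leq b/5$ if $\Delta_1\leq\tau$. Thus
\begin{equation}\label{bad}
\P(\mathcal B)\leq\frac2\gamma\E\eta_n+2\P\Big(\sup_{k\geq0}\Delta_k>\tau\Big).
\end{equation}

We use Lemma~\ref{matrices} outside $\mathcal B$, and the bound
$\|B_0^{\pm1}\|\leq e^{Mn}$ on $\mathcal B$. This gives
\[
\ln\|W_NB_0\|-\ln\|W_N\|\geq\ln\|B_0\|-2Mn\Delta_1-\ln2-2Mn\one_{\mathcal B}.
\]
The left side has expectation $(N+1)nL_{(N+1)n}-NnL_{Nn}$, and these numbers
converge to $nL$ in the Ces\`aro sense. Hence
\[
\delta_n\leq2\E\Delta_1+\frac1n+2\P(\mathcal B).
\]
Fix $k_0\geq1$. In \eqref{bad}, we estimate the scales $k<k_0$ by Markov's
inequality, and the others by Theorem~\ref{maximal}. The term
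$4\theta\delta_n=\delta_n/2$ which appears can be absorbed on the left. So, with
$C$ depending only on $r$ and $\gamma$,
\begin{equation}\label{delta-bound}
\delta_n\leq C\Big(\frac1n+\E\eta_n+\sum_{k=1}^{k_0}\E\Delta_k
+2^{-k_0/4}+\P(D_n>t_*)\Big).
\end{equation}

We apply this to $\mu_p$. For fixed $n$ and $k$, the functions $\eta_n$ and
$\Delta_k$ are continuous, so their expectations converge to those for $\mu$
as $p\to\infty$. As $n\to\infty$, we have $\E_\mu\eta_n\to0$ by the assumption
on the gap, and $\E_\mu\Delta_k\leq\delta_n(\mu)\to0$. Letting first $p$, then
$n$, and then $k_0$ tend to infinity in \eqref{delta-bound}, we get
$\lim_n\limsup_p\delta_n(\mu_p)=0$. The result follows, since
\[
|L(\mu_p,s)-L(\mu,s)|\leq M\delta_n(\mu_p)+|L_n(\mu_p,s)-L_n(\mu,s)|
+M\delta_n(\mu).\qedhere
\]
\end{proof}

Conversely, convergence of the exponents excludes averaged losses of every
size. This follows from the maximal inequality for superadditive processes
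(see \cite{AK}), whose short proof we recall.

\begin{lemma}\label{converse}
Let $A$ be $(r,M)$-bounded at height $s$. For every invariant measure and
every $t>0$ we have $\P(D_n>t)\leq\delta_n/t$. In particular, if $\mu_p\to\mu$
and $L(\mu_p,s)\to L(\mu,s)$, then \eqref{crit} holds with any $t>0$ in place
of $t_*$.
\end{lemma}

\begin{proof}
With $B_j=A_n^s\circ T^{jn}$, define for integers $j<j'$
\[
U[j,j')=\frac1{Mn}\int_\T
\ln\frac{\|B_{j'-1}\|\cdots\|B_j\|}{\|B_{j'-1}\cdots B_j\|}\,dy .
\]
This process is stationary and nonnegative, and $\E U[0,N)\leq N\delta_n$. The
sum of its values on disjoint subintervals of $[0,N)$ is at most $U[0,N)$.
Also, $D_n=\sup_k2^{-k}U[0,2^k)$.

Fix $k_1$, and call $j$ marked if $U[j,j+2^k)>t2^k$ for some $k\leq k_1$.
Going from left to right, we can cover the marked points of $[0,N-2^{k_1}]$ by
disjoint intervals of this kind. So their number is at most $U[0,N)/t$. Take
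expectations, divide by $N$, and let $N\to\infty$ and then $k_1\to\infty$.
This proves the inequality. For the last claim, note that
$\delta_n(\mu_p)\to\delta_n(\mu)$ as $p\to\infty$.
\end{proof}

\section{Continuity of the Lyapunov exponent}\label{sec-continuity}

We are ready to prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{propagation}]
Choose $r$, $M$ and $\gamma\in(0,1]$ such that, for all $s\in I$, $A$ is
$(r,M)$-bounded at height $s$ and $\gap(\mu,s)\geq\gamma M$. Let
$t_*=t_*(r,\gamma)$ be given by Theorem~\ref{criterion}. We now indicate the
height by a superscript.

For fixed $N$ and $(w,x)$, the function $s\mapsto\int f_N^s\,dy$ is convex and
has absolute value at most $1$ on the $r$-neighborhood of $I$. So it is
$2/r$-Lipschitz on $I$, and $s\mapsto D_n^s(w,x)$ is $4/r$-Lipschitz there. If
$s,s'\in I$ and $|s-s'|\leq rt_*/8$, it follows that
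\[
\{D_n^s>t_*\}\subset\{D_n^{s'}>t_*/2\}.
\]
Suppose that the exponents converge at height $s'$. By Lemma~\ref{converse},
\eqref{crit} holds at height $s$. By Theorem~\ref{criterion}, the exponents
converge at height $s$. Finitely many such steps reach every point of $I$.
\end{proof}

To treat the skew-shift, let $z_p=(\alpha_p,\lambda_p,E_p)$ converge to
$z=(\alpha,\lambda,E)$, and put
\[
\Omega=\{z,z_1,z_2,\dots\}\times\T^{d-2},\qquad x=x_{d-1},\qquad y=x_d .
\]
Let $S$ fix the parameter and act on $(x_1,\dots,x_{d-2})$ by the skew-shift
with the corresponding frequency. Let $\psi=0$, and let $\phi$ be $x_{d-2}$ if
$d>2$ and the frequency if $d=2$. Then \eqref{twist} contains all the maps
$T_{\alpha_p}$ and $T_\alpha$, and \eqref{schr} defines a single cocycle over
it. Let $\mu_p$ and $\mu$ be the products of the Dirac masses at $z_p$ and $z$
with Haar measure. Then $\mu_p\to\mu$, and we must show that
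$L(\mu_p,0)\to L(\mu,0)$. We are free to discard finitely many $z_p$.

It remains to find one height at which the exponents converge. The simplest
case is that of a uniformly hyperbolic $A^s$. There $L(\nu,s)$ is, for every
invariant measure $\nu$, the integral of one continuous function, namely the
logarithm of the expansion along the unstable line. So convergence is
automatic. We will use the standard fact that if
\begin{equation}\label{cone}
|E-\lambda v|\geq b>2\quad\text{everywhere at height }s,
\end{equation}
then $A^s$ maps the cone $\{|\zeta_1|\geq|\zeta_2|\}\subset\C^2$ strictly into
itself, and multiplies $|\zeta_1|$ by at least $b-1$ on it. Hence $A^s$ is
uniformly hyperbolic, also for nearby parameters, and $\|A_N^s\|\geq(b-1)^N$.

We also need Herman's inequality \cite{H}. Suppose that
\[
v=\sum_{|l|\leq q}v_l(x_1,\dots,x_{d-1})e^{2\pi ily},\qquad q\geq1,
\]
and let $\chi=-\ln|\lambda v_{-q}|$. The matrix $Y^{qN}A_N^s$ is a polynomial
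in $Y=e^{2\pi i(y+is)}$, and its constant term has norm
$\exp(-\sum_{j<N}\chi\circ T^j)$. By subharmonicity,
\begin{equation}\label{herman}
\frac1N\int_\T\ln\|A_N^s\|\,dy\geq2\pi qs-\chi_N,\qquad
\chi_N=\frac1N\sum_{j=0}^{N-1}\chi\circ T^j .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{rational}]
Write $\Phi(s)=\frac1N\int\ln\|A_N^s\|\,dy$ for the parameter $z$. It is enough
to find $s_1\geq0$ at which \eqref{cone} holds, and such that $\Phi$ has a
positive lower bound on $[0,s_1]$, uniformly in $N$ and $x_1,\dots,x_{d-1}$.
Indeed, Corollary~\ref{y-independent} and $\Lambda_2^s=-\Lambda_1^s$ then bound
$\gap(\mu,s)$ from below on $[0,s_1]$, and Theorem~\ref{propagation} applies.

Suppose that $u$ is a trigonometric polynomial of degree $q$ and
$|\lambda\hat u(q)|>1$. Then \eqref{cone} holds at all large heights, and
\eqref{herman} gives $\Phi(s)\geq\ln|\lambda\hat u(q)|>0$ for $s\geq0$.

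For general $u$ we use the argument of Sorets and Spencer \cite{SS}. Let $u$
be holomorphic near $|\operatorname{Im}y|\leq2\rho$. For each $a\in\C$, the
function $u-a$ vanishes at only finitely many heights in $[0,\rho]$. By
compactness, and since large $|a|$ cause no difficulty, there is $\epsilon>0$
with the following property: for every $a\in\C$ there is $s_1\in[0,\rho]$ with
$\min_{y\in\T}|u(y+is_1)-a|\geq\epsilon(1+|a|)$. Take $a=E/\lambda$ and put
$R=|\lambda|+|E|$. For large $|\lambda|$, \eqref{cone} holds at height $s_1$
with $b=\epsilon R$. Thus $\Phi(s_1)\geq\ln R-C_u$, while trivially
$\Phi(2\rho)\leq\ln R+C_u$, with $C_u$ depending only on $u$. By convexity,
$\Phi\geq\ln R-3C_u$ on $[0,s_1]$. This is positive if $|\lambda|$ is large.
\end{proof}

For a general trigonometric polynomial the leading coefficient $v_{-q}$ may
have zeros, and then \eqref{cone} need not hold at any height. Instead we
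apply the criterion directly, using that $t_*$ does not depend on $M$.

\begin{proof}[Proof of Theorem~\ref{main}]
If $v$ depends only on $x_1$, the cocycle is an analytic cocycle over a circle
rotation. The exponent of such cocycles is jointly continuous in the frequency
and the cocycle at every irrational frequency, by \cite{BJ} and, for complex
cocycles, \cite[Theorem 1.5]{AJS}. Otherwise, we discard the coordinates after
the last one on which $v$ depends. So we may assume that $d\geq2$ and that $v$
has degree $q\geq1$ in $y=x_d$. As $v$ is real, neither $v_q$ nor $v_{-q}$
vanishes identically.

If $L(\mu,0)=0$, continuity follows from upper semicontinuity and $L\geq0$. If
$L(\mu,0)>0$ and $\lambda=0$, the limit cocycle is a constant hyperbolic
matrix, and continuity follows from uniform hyperbolicity. So assume that
$L(\mu,0)>0$, and that $\lambda$ and all $\lambda_p$ are nonzero.

By convexity, $L(\mu,s)\geq L(\mu,0)$ either for all $s\geq0$ or for all
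$s\leq0$. We treat the first case; the second is the same with $v_q$ in place
of $v_{-q}$. Since $\alpha$ is irrational, $\P_\mu$ is ergodic, and
$\gap(\mu,s)=2L(\mu,s)\geq2L(\mu,0)>0$ for $s\geq0$. By
Theorem~\ref{propagation}, it suffices to prove convergence at one large
height $s$.

There is a constant $C_0\geq0$, independent of $p$, such that
\begin{equation}\label{upper}
\ln\|A^{\pm1}\|\leq2\pi q|\operatorname{Im}y|+C_0
\qquad\text{for }|\operatorname{Im}x|\leq1 .
\end{equation}
So $A$ is $(1,M)$-bounded at height $s\geq0$, with $M=2\pi q(s+2)+C_0$. The
logarithm of the modulus of a nonzero trigonometric polynomial is integrable,
so $\bar\chi=\E_\mu\chi$ is finite. By \eqref{herman},
$\gap(\mu,s)\geq4\pi qs-2\bar\chi$. Let $t_*=t_*(1,1)$, and fix $s$ so large
that
\[
\gap(\mu,s)\geq M,\qquad t_*M\geq C_0+\bar\chi+1 .
\]
It remains to check \eqref{crit}. By \eqref{herman} and \eqref{upper},
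\[
M\int_\T\Delta_k\,dy\leq C_0+\chi_{2^kn}
\leq C_0+\bar\chi+\frac1{2^k}\sum_{j=0}^{2^k-1}|\chi_n-\bar\chi|\circ T^{jn}.
\]
The maximal ergodic inequality now gives
\[
\P_{\mu_p}(D_n>t_*)\leq\E_{\mu_p}|\chi_n-\bar\chi| .
\]
For fixed $j$, the maps $T_{\alpha_p}^j$ and $T_\alpha^j$ differ by a
translation which tends to zero. Translations act continuously on $L^1(\T^d)$,
and $\ln|\lambda_p|\to\ln|\lambda|$. Hence the right side tends to
$\E_\mu|\chi_n-\bar\chi|$ as $p\to\infty$. This in turn tends to $0$ as
$n\to\infty$, by the ergodic theorem. So \eqref{crit} holds, and
Theorem~\ref{criterion} gives $L(\mu_p,s)\to L(\mu,s)$.
\end{proof}

\appendix

\section{Estimates for bounded plurisubharmonic functions}\label{app}

In this appendix we prove Lemma~\ref{potential}. The arguments are standard;
compare \cite{BGS} and \cite{B2}.

\begin{proof}[Proof of (i)]
The function $U=F(\cdot,y)$ is subharmonic, and $|U|\leq1$ on
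$|\operatorname{Im}\xi|<r$. On the rectangle $|\operatorname{Re}\xi|<4$,
$|\operatorname{Im}\xi|<r/2$, write
\[
U(\xi)=\int\ln|\xi-\zeta|\,d\nu(\zeta)+H(\xi),
\]
where $\nu$ is the Riesz measure of $U$ restricted to the rectangle and $H$ is
harmonic. Testing against a cutoff function shows that $\nu$ has mass at most
$C$. Then $H$ has $L^1$ norm at most $C$ on the rectangle, so
$|\nabla H|\leq C$ on $[-3,3]$. For every $\zeta\in\C$,
\[
\int_\R\Big|\ln\frac{|\xi+t-\zeta|}{|\xi-\zeta|}\Big|^2d\xi
\leq\int_\R\Big|\ln\frac{|\xi+t|}{|\xi|}\Big|^2d\xi=C|t|.
\]
The claim follows from Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of (ii)]
Subtract the mean from $F$, so that $|F|\leq2$ and
$\int_{[-2,2]\times\T}|F|=4a$. Put $\eta=a^{1/3}$. The case $a=0$ is clear by
continuity. If $\eta>r/100$, the claim holds for large $C$, because the set in
question is empty for $\tau>2$. So let $0<\eta\leq r/100$.

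We first bound $F$ from above. Let $P_\sigma$ be the Poisson kernel of the
half-plane at distance $|\sigma|$ from $\R$. If $U\leq2$ is continuous and
subharmonic on the strip of half-width $r$, then for $|t|\leq7/4$ and
$0<|\sigma|\leq r/4$,
\[
U(t+i\sigma)\leq\int_{-2}^2P_\sigma(t-t')\max\{U(t'),0\}\,dt'+C|\sigma|.
\]
This is the maximum principle in a rectangle with base $[-2,2]$ and height
$r/2$, whose other three sides have harmonic measure at most $C|\sigma|$.
Applying it in each variable, we get
\[
F(\xi+i\sigma,y+i\sigma')\leq
\big((P_\sigma\otimes P_{\sigma'})*(|F|\one_{[-2,2]^2})\big)(\xi,y)
+C(|\sigma|+|\sigma'|)
\]
in the corresponding range. For fixed $(\sigma,\sigma')$, the convolution has
integral $16a$ over $\R^2$. So the sub-mean inequality on polydiscs of radius
$\eta$ gives
\begin{equation}\label{above}
F\leq C(a\eta^{-2}+\eta)=C_1\eta
\end{equation}
at all points whose coordinates have real parts in $[-3/2,3/2]$ and imaginary
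parts in $[-10\eta,10\eta]$. This takes care of the set $\{F>\tau\}$.

For the lower bound we use Cartan's estimate in the following form: if
$U\leq0$ is subharmonic on the unit disc and $U(0)\geq-1$, then
\begin{equation}\label{cartan}
|\{t\in[-1/2,1/2]:U(t)<-b\}|\leq Ce^{-cb},\qquad b>0.
\end{equation}
Indeed, the Riesz representation and Harnack's inequality give
$U(t)\geq\int_{|\zeta|<3/4}\ln|t-\zeta|\,d\nu(\zeta)-C$ on this interval, with
$\nu$ of mass at most $C$. Jensen's inequality then gives
$\int_{-1/2}^{1/2}e^{-cU}dt\leq C$.

Cover $[-1,1]\times[0,1]$ by at most $C\eta^{-2}$ squares of side $\eta$
contained in it. Each square contains a point $z_0$ with
$F(z_0)\geq-4a\eta^{-2}=-4\eta$. By \eqref{above}, for every unit vector
$e\in\R^2$ the estimate \eqref{cartan} applies to
\[
U(t)=\frac{F(z_0+4\eta te)-C_1\eta}{(C_1+4)\eta}.
\]
The square lies within distance $2\eta$ of $z_0$. Integrating in polar
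coordinates, we find that $\{F<-\tau\}$ meets it in a set of measure at most
$C\eta^2e^{-c\tau/\eta}$. Summing over the squares completes the proof.
\end{proof}

\begin{proof}[Proof of (iii)]
We may assume $a>0$. By (ii),
\[
\osc_QF\leq2\big\langle|F-\av F_{[-2,2]}|\big\rangle_Q
\leq2\int_0^\infty\min\{1,CKe^{-c\tau a^{-1/3}}\}\,d\tau
\leq Ca^{1/3}\ln K.\qedhere
\]
\end{proof}

\end{document}
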